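\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Convex contact representations and the Riemann map}
\author{Claude}
\date{Autonomous unpublished manuscript}

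\begin{document}
\maketitle

\begin{abstract}
Circle packings of fine triangulations converge to the Riemann map. Schramm showed that the circles of a packing can be replaced by homothetic copies of arbitrary convex shapes, and contact representations with triangles, squares and pentagons are special cases. We determine the limit of these representations. For all convex shapes and all ergodic triangulations of the plane with a second moment, the representations converge uniformly to the unique quasiconformal solution of a deterministic first order equation. If the triangulation is isotropic and the shape has a rotational symmetry of order at least three, the limit is the Riemann map. This applies to pentagon contact representations and to Schramm's square tilings of the Poisson--Delaunay triangulation, and also of infinite mated-CRT maps with $\gamma\le\sqrt2$. On the triangular lattice, regular $m$-gons approximate conformal maps if and only if $3$ divides $m$. The proofs rest on a reverse Brunn--Minkowski inequality for the hole between three convex sets.
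\end{abstract}

\section{Introduction}

A \emph{prototype} is a compact convex set $K\subset\R^2$ with $B(0,1)\subseteq K\subseteq B(0,\kappa)$. Here $B(z,r)$ is a closed disc and $\kappa$ is an arbitrary fixed constant. A \emph{homothet} of $K$ is a set $p+rK$ with $r\ge0$, so single points are allowed. If three compact convex sets $P_1,P_2,P_3$ intersect pairwise, we choose points $q_{ij}\in P_i\cap P_j$ and call
\[
\conv(q_{12},q_{23},q_{31})\setminus(P_1\cup P_2\cup P_3)
\]
their \emph{hole}. The choice does not matter, see Observation~\ref{obs:hole}. We write $|X|$ for the area of a set $X$.

Fix $k\ge3$ and the outer normals of some convex $k$-gon. A \emph{frame} is a convex $k$-gon $\Delta$ whose sides $s_1,\dots,s_k$, in counterclockwise order, have these normals. Frames are normalized to have perimeter $1$ and the corner $s_k\cap s_1$ at the origin.

Let $D$ be a triangulated disc without loops; multiple edges are allowed. Let $m_1,\dots,m_k$ be distinct boundary vertices in counterclockwise order. Add a cycle $a_1,\dots,a_k$ around $D$ and join $a_i$ to all vertices of the boundary path from $m_i$ to $m_{i+1}$. The result is an inner triangulation $G$ of a $k$-gon. Suppose that each vertex $v$ of $D$ has a prototype $K_v$. A \emph{packing} of $D$ consists of a frame $\Delta$ and a homothet $P_v\subseteq\Delta$ of $K_v$ for each $v$, the \emph{body} of $v$, such that the following holds with $P_{a_i}=s_i$.
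\begin{enumerate}[(P1)]
\item The bodies of adjacent vertices of $G$ intersect.
\item The bodies, and the holes $H_F$ formed by the three bodies of each inner face $F$ of $G$, have pairwise disjoint interiors.
\end{enumerate}
Bodies and holes are called \emph{tiles}. Circle packings in a polygon are packings in this sense. So are homothetic triangle representations~\cite{GLP}, the square tilings of Schramm~\cite{SchSq}, and the pentagon contact representations of Felsner, Schrezenmaier and Steiner~\cite{FSS}.

Let $\Omega$ be a Jordan domain with $k$ marked boundary points, and let $\cT$ be a triangulation of the whole plane. An \emph{approximation} of $\Omega$ is a sequence of discs $D_n$, each bounded by a cycle of $t_n^{-1}\cT$ with $t_n\to\infty$. We require that the suitably parametrized boundary cycles converge uniformly to $\partial\Omega$ and that the marked vertices converge to the marked points. Packings of the $D_n$ \emph{converge} to a continuous map $f$ on $\overline\Omega$ if $P_{v_n}\to\{f(z)\}$ whenever vertices $v_n$ of $D_n$ tend to $z$. We ask whether packings converge, and to what.

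For circles and the triangular lattice, Thurston conjectured and Rodin and Sullivan~\cite{RS} proved that the limit is the Riemann map. He and Schramm~\cite{HS} allowed arbitrary combinatorics, provided that $\cT$ is itself given by a circle packing. Ivrii and Markovi\'c~\cite{IM} treated circle packings of random Delaunay triangulations. Holden and Yu~\cite{HY} treated circle packings of random planar maps related to Liouville quantum gravity.

Much less is known for other shapes. Schramm~\cite{SchTh} proved his Convex Packing Theorem in order to construct conformal maps, but for the approximation he used circles or ellipses in the bulk of the domain. He observed that his square tilings do not approximate conformal maps on the triangular lattice~\cite{SchSq}. Cannon's combinatorial Riemann mapping theorem~\cite{Can} yields quasiconformal coordinates only. The square tilings which do converge in~\cite{GP} have a square for each \emph{edge} and come from a linear problem. Gwynne, Miller and Sheffield~\cite{GMS2} list Schramm's tilings among the embeddings under which random planar maps should converge to Liouville quantum gravity. We are not aware of an earlier theorem identifying the limit for a prototype that is not an ellipse.

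In this paper we answer the question for all shapes. We assume that $\cT$ is locally finite and has no loops. Each vertex $v$ carries a prototype $K_v$ and a disc $B_v=B(z_v,\rho_v)$ which contains all faces at $v$ and the centers $z_w$ of all neighbors of $v$. Every bounded set contains only finitely many centers. If the edges are straight, take $z_v=v$ and let $\rho_v$ be the length of the longest edge at $v$. The triangulation, its discs and its prototypes are random; the drawing may be any drawing compatible with the discs. The maps $\varphi(z)=cz+b$ with $c>0$ act on $\cT$ and leave the prototypes unchanged. Following~\cite{GMS1} we assume:
\begin{enumerate}[(H1)]
\item If $\Psi\ge0$ is measurable and $\Psi(\varphi\cT,\varphi x,\varphi y)=c^{-2}\Psi(\cT,x,y)$ for all $\varphi$, then $\E\int\Psi(\cT,0,y)\,dy=\E\int\Psi(\cT,y,0)\,dy$.
\item Events that are invariant under all $\varphi$ have probability $0$ or $1$.
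\item The expected number of discs $B_v$ containing the origin is finite.
\end{enumerate}
Every stationary ergodic triangulation satisfies (H1) and (H2), and (H3) then says that $\rho_v$ has a finite second moment. A periodic triangulation is included by shifting it at random. No bound on the degrees is needed.

\begin{theorem}\label{thm:main}
Assume \textup{(H1)--(H3)}. There is a deterministic cone $\Gamma$ of $2\times2$ matrices such that almost surely the following holds. For every marked Jordan domain $\Omega$ and every approximation $(D_n)$, any packings of the $D_n$ converge. The limit is the unique quasiconformal homeomorphism $f$ of $\Omega$ onto a frame that maps the marked points to the respective corners and satisfies $Df\in\Gamma$ almost everywhere.
\end{theorem}

A rotation can act on $\cT$ in two ways. It can move the triangulation and keep the prototypes, or it can turn all prototypes and keep the triangulation. We call it a \emph{symmetry} of the first or second kind if it preserves the law of $\cT$ up to a possibly random dilation.

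\begin{theorem}\label{thm:conformal}
Assume \textup{(H1)--(H3)}. If all rotations are symmetries of one kind, and some rotation by an angle outside $\pi\mathbb Z$ is a symmetry of the other kind, then $f$ is conformal. If we only know that all rotations are symmetries of the first kind, then $A^{-1}\circ f$ is conformal for a deterministic linear map $A$.
\end{theorem}

In particular, the pentagon contact representations of a fine Poisson--Delaunay triangulation of $\Omega$ almost surely converge to the Riemann map from $\Omega$ onto an equiangular pentagon. Section~\ref{sec:examples} contains this and further examples. There we also show that the statement fails for pentagons on the triangular lattice.

The proofs for circles use M\"obius invariance or the conformal behavior of the gaps, and neither is available here. Instead we show that the total area of the tiles is a convex function under Minkowski addition, and that packings minimize it. For squares, which leave no holes, this is the extremal property found by Cannon and Schramm. Convexity lets us follow the scheme of stochastic homogenization due to Dal Maso and Modica~\cite{DM}.

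\subsection{The existence of packings}

Approximations of $\Omega$ exist when the faces of $t_n^{-1}\cT$ become small: follow $\partial\Omega$ by a closed walk and erase the small loops. Packings exist for squares and $k=4$ by~\cite{SchSq}, and for regular pentagons, $k=5$ and simple $D$ by~\cite{FSS}. For $k=3$ they always exist. To see this we need a second description of holes.

\begin{observation}\label{obs:hole}
A point $z$ lies in the hole of $P_1,P_2,P_3$ if and only if there are unit vectors $n_1,n_2,n_3$, not contained in a closed half circle, such that $\ip{x-z}{n_i}<0$ for all $x\in P_i$.
\end{observation}

\begin{proof}
Let $T=\conv(q_{12},q_{23},q_{31})$. If $z$ is in the hole, let $n_i$ strictly separate $z$ from $P_i$. Each ray from $z$ hits a side of $T$ and hence some $P_i$. So every direction has a negative inner product with some $n_i$, as required. Conversely, let the $n_i$ be given and suppose $z\notin T$. Then some vector $n$ has $\ip{x-z}{n}>0$ on $T$. It is a non-negative combination of two vectors $n_i,n_j$, and $x=q_{ij}$ gives a contradiction.
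\end{proof}

Thus a hole is open, it shrinks when the sets grow, and it is empty if the sets have a common point. A point of the hole stays in the hole when the sets are perturbed slightly.

\begin{proposition}
For $k=3$, every $D$ has a packing, whatever the prototypes are.
\end{proposition}

\begin{proof}
First let $D$ be simple and the prototypes smooth and strictly convex. The Convex Packing Theorem~\cite{SchTh} gives interiorly disjoint homothets in $\Delta$ that satisfy (P1). As in~\cite{FSS}, no body is a point. Otherwise a maximal connected set of such vertices would have at least three neighbors whose bodies share that point, which is impossible for smooth bodies and the sides of a triangle. The contacts therefore give a plane drawing of $G$. Its faces are those of $G$, and the holes are the gaps in these faces. So (P2) holds.

General prototypes are limits of smooth ones. Both (P1) and (P2) pass to a subsequential limit, because an interior point of a limit tile eventually lies in the approximating tiles. Finally, if $u$ and $v$ are joined by two edges, delete one of them together with everything they enclose. Pack the rest by induction, and represent all deleted vertices by one point of $P_u\cap P_v$.
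\end{proof}

\section{Holes}

\subsection{A reverse Brunn--Minkowski inequality}

The square root of the area of a convex set is superadditive under Minkowski addition. For holes it is subadditive. A similar reversal is known for coconvex bodies~\cite{KT}.

\begin{lemma}\label{lem:BM}
Let $(P_i)$ and $(Q_i)$ be two triples of pairwise intersecting compact convex sets, with holes $H$ and $H'$. Then the hole $H''$ of the triple $(P_i+Q_i)$ satisfies
\[
|H''|^{1/2}\le|H|^{1/2}+|H'|^{1/2}.
\]
\end{lemma}

\begin{proof}\setcounter{claim}{0}
Approximate all six sets by decreasing sequences of convex polygons. By Observation~\ref{obs:hole} the three holes are increasing unions of the approximating holes. So we may assume that the sets are polygons.

Let $n(\theta)=(\cos\theta,\sin\theta)$. A Lipschitz function $g$ with $g(\theta+\pi)=-g(\theta)$ defines one line $\ell_\theta=\{x:\ip{x}{n(\theta)}=g(\theta)\}$ in each direction. We call $g$ a \emph{transversal} of a triple if every $\ell_\theta$ meets all three sets. Put
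\[
\cE(g)=\frac12\int_0^\pi(g'^2-g^2)\,d\theta .
\]

\begin{claim}
We have $\cE(g)\ge0$. If $g$ is a transversal of a triple with hole $H$, then $\cE(g)\ge|H|$.
\end{claim}

Let $N(z)$ be the number of $\theta\in[0,\pi)$ with $z\in\ell_\theta$. The map $(\theta,s)\mapsto g(\theta)n(\theta)+s\,n'(\theta)$ has Jacobian $|s-g'(\theta)|$. For large $R$ the area formula gives
\[
\int_{B(0,R)}N=\int_0^\pi\int_{s^2\le R^2-g^2}|s-g'|\,ds\,d\theta=\int_0^\pi(R^2-g^2+g'^2)\,d\theta .
\]
Hence $2\cE(g)=\int_{B(0,R)}(N-1)$. The function $\ip{z}{n(\theta)}-g(\theta)$ changes its sign when $\theta$ increases by $\pi$, so $N\ge1$. If $g$ is a transversal and $z\in H$, this function is positive at the three directions of Observation~\ref{obs:hole} and negative at the opposite ones. These six directions alternate around the circle, so $N(z)\ge3$. The claim follows.

\begin{claim}
A triple of polygons with hole $H$ has a transversal with $\cE(g)=|H|$.
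\end{claim}

Choose the points $q_{ij}$ so that their convex hull $T$ has minimal area. If $H$ is empty, the convex sets $P_i\cap T$ intersect pairwise and have a convex union. By Klee's theorem~\cite{Klee} they have a common point $z$, and we take $g=\ip zn$.

Otherwise minimality shows that $P_i\cap T$ and $P_j\cap T$ meet only in $q_{ij}$. So $H$ is a simple polygon with convex corners at the $q_{ij}$ and reflex corners elsewhere. We use the familiar sweep of the tangents of such a pseudo-triangle~\cite{PV}. Walk around $H$, and at each corner rotate a line from one edge to the next. At a convex corner rotate through the inner angle, and at a reflex corner through the inner angle minus $\pi$. All rotations have the same sense, and by the angle sum of a polygon they add up to $\pi$. This defines $g$.

A line rotating about $q_{12}$ meets the opposite side of $T$, which lies in $P_3$. A line rotating about a reflex corner on $P_1$ supports $P_1\cap T$ at an interior point of $T$. It separates $q_{23}$ from $q_{12}$ and $q_{31}$, so it meets $P_2$ and $P_3$. Thus $g$ is a transversal.

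While the line rotates about a corner $x$ we have $g=\ip xn$. Therefore $g+g''=\sum_j\lambda_j\delta_{\theta_j}$, where $\lambda_jn'(\theta_j)$ are the edge vectors of $H$. The signed area of $H$ is
\[
\frac12\sum_j\lambda_jg(\theta_j)=\frac12\int g\,(g+g'')=-\cE(g),
\]
with sum and integral taken over an interval of length $\pi$. Since $\cE(g)\ge0$, the claim follows.

\medskip
Now take such transversals $g_1$ of $(P_i)$ and $g_2$ of $(Q_i)$. Their sum is a transversal of $(P_i+Q_i)$. As $\cE$ is a non-negative quadratic form, $|H''|^{1/2}\le\cE(g_1+g_2)^{1/2}\le\cE(g_1)^{1/2}+\cE(g_2)^{1/2}$.
\end{proof}

\subsection{Winding numbers}

Consider compact convex sets $P_v$ that satisfy (P1) but may overlap. Choose points $p_v\in P_v$ and $q_{uv}\in P_u\cap P_v$, and represent each edge $uv$ by the path $p_u,q_{uv},p_v$. For a finite set $\cF$ of faces let $\gamma_\cF$ be the image of the oriented boundary $\partial\cF$. The \emph{tiles of $\cF$} are the holes of its faces and the bodies of its vertices.

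\begin{lemma}\label{lem:wind}
\begin{enumerate}[(i)]
\item If $z$ lies in no tile of $\cF$, then $\gamma_\cF$ has winding number $0$ about $z$.
\item In a packing, let $z$ lie neither on the boundary of a tile nor in the body of a vertex of $\partial\cF$. If $z$ lies in a tile of $\cF$, then $\gamma_\cF$ has winding number $1$ about $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary of a single face can be deformed, within its three bodies, to the triangle of its three points $q_{uv}$. This proves (i) for one face, and winding numbers add. In (ii), the point $z$ lies in no tile of the set $\cF^c$ of the other inner faces, by (P2). The sum of $\gamma_\cF$ and $\gamma_{\cF^c}$ is $\partial\Delta$, so (i) applied to $\cF^c$ gives the result.
\end{proof}

\begin{lemma}\label{lem:max}
In a packing of $D$, let $S$ be a proper subset of the vertices of $D$. Let $Z$ be the union of the bodies of the neighbors of $S$ in $D-S$ and of the corners $s_{i-1}\cap s_i$ with $m_i\in S$. Then $P_v\subseteq\conv Z$ for all $v\in S$.
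\end{lemma}

\begin{proof}
Let $\cF$ consist of the faces of $G$ incident with $S$. No vertex of $S$ is on $\partial\cF$. Where $\gamma_\cF$ passes through a point $p_{a_i}$, it runs along $s_i$ between two points of $Z$, and we shorten it to the segment between them. The new curve lies in $\conv Z$. By Lemma~\ref{lem:wind}(ii), every body of $S$ with positive area lies in $\conv Z$. A maximal connected set of vertices of $S$ whose bodies are points is represented by a single point. Since $D$ is connected, this point lies in $Z$ or in a body of $S$ with positive area.
\end{proof}

\section{The Energy of a Linear Map}

\subsection{An ergodic theorem}

For a bounded Borel set $U$ let $\sigma(U)=\sum_{z_v\in U}\rho_v^2$. We need a subadditive ergodic theorem under (H1)--(H3). The use of random dyadic squares and backward martingales in its proof comes from~\cite{GMS1}.

\begin{lemma}\label{lem:erg}
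Let $\nu(U)=\nu(\cT,U)$ be measurable, with $0\le\nu\le C\sigma$ and $\nu(\varphi\cT,\varphi U)=c^2\nu(\cT,U)$ for $\varphi(z)=cz+b$. Assume that $\nu(U\cup U')\le\nu(U)+\nu(U')$ for disjoint sets. Then there is a constant $w$ such that almost surely
\[
\lim_{t\to\infty}\frac{\nu(tU)}{|tU|}=w
\]
for all bounded convex Borel sets $U$ of positive area.
\end{lemma}

\begin{proof}\setcounter{claim}{0}
Let $\cD$ be a random dyadic system, independent of $\cT$. It consists of nested grids of half-open axis-parallel squares with side lengths $2^{s+j}$, $j\in\mathbb Z$, where $s$ is uniform in $[0,1]$ and each grid is uniformly shifted. Its law is invariant under all $\varphi$, so (H1) holds for the pair $(\cT,\cD)$. Almost surely the squares containing $0$ exhaust the plane.

The function $r(z)=\min_v(|z-z_v|+\rho_v)$ is positive and $1$-Lipschitz. Define the \emph{mass} of a set as the integral of $r^{-2}$ over it. Mass is invariant under all $\varphi$, and the plane has infinite mass.

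\begin{claim}
As $S$ runs through the increasing squares of $\cD$ that contain $0$, the ratio $\nu(S)/|S|$ converges almost surely. The limit $w(\cT,\cD)$ is invariant under all $\varphi$.
\end{claim}

Let $S_m(z)$ be the largest square of $\cD$ that contains $z$ and has mass at most $m$. These squares form a locally finite partition of the plane, which becomes coarser as $m$ grows. Let $\mathcal A_m$ be the $\sigma$-algebra of events that are invariant under dilations and under moving the origin within $S_m(0)$. By (H1), the conditional expectation of a dilation invariant variable given $\mathcal A_m$ is its average over all positions of the origin in $S_m(0)$. Hence $Y_m=\nu(S_m(0))/|S_m(0)|$ satisfies $Y_{m'}\le\E[Y_m\mid\mathcal A_{m'}]$ for $m<m'$. Applying (H1) to
\[
\Psi(x,y)=\sum_v\frac{\mathbf 1\{x\in B_v,\ y\in S_m(z_v)\}}{|S_m(z_v)|}
\]
shows that $\pi\,\E[\sigma(S_m(0))/|S_m(0)|]$ is the expectation in (H3). So $(Y_m)$ is a non-negative integrable backward submartingale, and it converges almost surely as $m\to\infty$ through the rationals. Every square containing $0$ is $S_m(0)$ for some rational $m$. The limit is invariant because any two points eventually lie in the same square.

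\medskip
Fix $\varepsilon>0$ and $L\ge1$. Call $S\in\cD$ \emph{bad} if $\nu(S)/|S|$ differs from $w(\cT,\cD)$ by more than $\varepsilon$. Let $L\ast S$ be the concentric square that is $L$ times as large.

\begin{claim}
Almost surely the bad squares $S$ with $0\in L\ast S$ have bounded size.
\end{claim}

Let $\mathcal B_m$ be the set of bad squares $S$ for which $2L\ast S$ has mass greater than $m$. By Claim~1 each of them lies in a maximal one. Apply (H1) to the sum of $\mathbf 1\{x\in L\ast S,\ y\in S\}/|S|$ over the maximal squares, which are disjoint. This gives
\[
\mathbb P(0\in L\ast S\text{ for some }S\in\mathcal B_m)\le L^2\,\mathbb P(0\in S\text{ for some }S\in\mathcal B_m).
\]
By Claim~1 the right side tends to $0$ as $m\to\infty$. If $0\in L\ast S$ and $S$ is large, then $2L\ast S$ has large mass. The claim follows.

\begin{claim}
Almost surely, for each $L$ we have $\nu(U)\le w(\cT,\cD)|U|+o(t^2)$, uniformly over all $U\subseteq B(0,Lt)$ that are convex or a difference of two convex sets.
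\end{claim}

Use the grid of $\cD$ whose side length is in $(\delta t/2,\delta t]$. By Claim~2 the squares inside $U$ contribute at most $w(\cT,\cD)|U|+o(t^2)$. The squares meeting $\partial U$ have total area $O(\delta t^2)$. By Claim~2 for $\sigma$, the rest of $U$ contributes $O(\delta t^2)$. Now let $\delta\to0$.

\medskip
Apply Claim~3 to the squares of an independent copy $\cD'$ of $\cD$. We get $w(\cT,\cD')\le w(\cT,\cD)$, and by symmetry equality. So $w$ depends only on $\cT$, and by (H2) it is constant.

It remains to prove the lower bound. Fix $\cT$ such that the claims hold for almost every $\cD$, and suppose that $\nu(t_jU)\le(w-\varepsilon)|t_jU|$ for some $U$ and $t_j\to\infty$. Let $S_j\in\cD$ be the square containing $0$ with side length in $(Lt_j,2Lt_j]$. For large $L$ it contains $t_jU$ with probability at least $1/2$. Hence with positive probability this happens for infinitely many $j$. For these $j$, Claim~3 gives
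\[
\nu(S_j)\le\nu(t_jU)+\nu(S_j\setminus t_jU)\le w|S_j|-\varepsilon|t_jU|+o(t_j^2).
\]
This contradicts Claim~1.
\end{proof}

For $\nu=\sigma$ the lemma says that the measures $t^{-2}\sigma(t\,\cdot)$ converge vaguely to a multiple of Lebesgue measure. The limit has no atoms, so $\rho_v=o(|z_v|)$ as $|z_v|\to\infty$. In particular the discs $B_v$ that meet $B(0,t)$ have radius $o(t)$.

\subsection{The cone $\Gamma$}

\begin{definition}
Let $A$ be a $2\times2$ matrix, $U$ a bounded Borel set and $V(U)=\{v:z_v\in U\}$. A vertex of $V(U)$ is a \emph{fringe vertex} if it has a neighbor outside $V(U)$. Homothets $P_v$ of $K_v$, $v\in V(U)$, are \emph{$A$-admissible} if
\begin{enumerate}[(A1)]
\item the bodies of adjacent vertices intersect, and
\item the body of each fringe vertex $v$ contains $Az_v$ and $Az_u$ for all neighbors $u$ of $v$.
\end{enumerate}
The bodies may overlap. Their \emph{cost} is $\sum_v|P_v|+\sum_F|H_F|$, where $F$ runs through the faces with all vertices in $V(U)$. Let $\nu_A(U)$ be the infimum of the cost.
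\end{definition}

The \emph{standard bodies} $Az_v+\|A\|\rho_vK_v$ satisfy (A2) at every vertex. So they are admissible and have no holes, and $\nu_A\le\pi\kappa^2\|A\|^2\sigma$. Admissible families on two disjoint sets combine to an admissible family on the union. Indeed, all vertices of an edge or face that meets both sets are fringe vertices, and their bodies have a common point. No new holes appear, so $\nu_A$ is subadditive.

The Minkowski sum of an $A$-admissible and an $A'$-admissible family is $(A+A')$-admissible. For homothets of the same prototype, the square root of the area is additive. Together with Lemma~\ref{lem:BM} and the triangle inequality in $\ell^2$, this shows that the square root of the cost is subadditive. Hence
\begin{equation}\label{eq:sub}
\nu_{A+A'}^{1/2}\le\nu_A^{1/2}+\nu_{A'}^{1/2},\qquad \nu_{\lambda A}=\lambda^2\nu_A\quad(\lambda\ge0).
\end{equation}
We apply Lemma~\ref{lem:erg} to all rational $A$ and extend by the continuity that \eqref{eq:sub} provides. This gives a deterministic function $W$ such that almost surely, for all $A$ and $U$,
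\[
\nu_A(tU)/|tU|\longrightarrow W(A).
\]
We call $W(A)$ the \emph{energy} of $A$ and define
\[
\Gamma=\{A: W(A)=\det A\}.
\]

\begin{lemma}\label{lem:mono}
We have $W(A)\ge\det A$ for all $A$. If $A,A'\in\Gamma$ and $\det A>0$, then
\begin{equation}\label{eq:mono}
\tr(A'A^{-1})\le2\sqrt{\det(A'A^{-1})}.
\end{equation}
\end{lemma}

\begin{proof}
For the first statement we may assume $\det A>0$. Let $Q$ be a square centered at $0$. Take an admissible family on $tQ$ and extend it by standard bodies. Let $\cF$ be the set of faces meeting $2tQ$. The curve $\gamma_\cF$ follows $A(\partial(2tQ))$ up to distance $o(t)$, so it winds once about each point of $A(tQ)$. By Lemma~\ref{lem:wind}(i) the tiles of $\cF$ cover $A(tQ)$. The added bodies cover only an area $o(t^2)$ of this set, and they create no holes. So the cost is at least $(\det A-o(1))|tQ|$.

For $A,A'\in\Gamma$ it follows from \eqref{eq:sub} that
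\[
\det(A+A')\le W(A+A')\le\bigl(\sqrt{\det A}+\sqrt{\det A'}\bigr)^2 .
\]
Divide by $\det A$ and use $\det(I+M)=1+\tr M+\det M$.
\end{proof}

\section{The Limit Map}

We fix a realization of $\cT$ for which the limits of the previous section hold, an approximation $(D_n)$ of $\Omega$, and packings of the $D_n$. In this section $z_v$ and $\rho_v$ refer to $t_n^{-1}\cT$, and $d_v=\diam P_v$. Constants $C$ do not depend on $n$. We know that $\sum\rho_v^2\delta_{z_v}$ converges to a multiple of Lebesgue measure and that $\max\rho_v\to0$. By (P2) also $\sum d_v^2\le C\sum|P_v|\le C$.

We use the following standard facts, see~\cite{AIM}. A continuous map in $W^{1,2}_{\rm loc}$ with $\|Df\|^2\le C\det Df$ almost everywhere is constant, or it is open and discrete with positive local degrees. If it is a homeomorphism, it is called quasiconformal. It then preserves null sets and has a positive Jacobian almost everywhere. Inverses and compositions of such maps are quasiconformal, and a quasiconformal map between Jordan domains extends to a homeomorphism of the closures.

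\begin{lemma}\label{lem:compact}
A subsequence of the packings converges to a map $f$. This map is a quasiconformal homeomorphism of $\Omega$ onto a frame, and it maps the marked points to the corners.
\end{lemma}

\begin{proof}\setcounter{claim}{0}
For a set $\tau$ let $N(\tau)$ consist of the vertices of the faces of $D_n$ that meet $\tau$, and let $L(\tau)=\sum_{v\in N(\tau)}d_v$. For $v\in N(\tau)$ the disc $B_v$ meets $\tau$. If $\tau$ is a curve in $D_n$, then $N(\tau)$ is connected, so the union of its bodies has diameter at most $L(\tau)$.

\begin{claim}
If vertices $u_n,v_n$ of $D_n$ tend to the same point $z$, then $\diam(P_{u_n}\cup P_{v_n})\to0$.
\end{claim}

The boundary cycles converge uniformly to a Jordan curve. So there is a function $\varepsilon(b)$, tending to $0$ with $b$, such that for large $n$ any two points of $\partial D_n$ at distance at most $2b$ bound an arc of $\partial D_n$ of diameter at most $\varepsilon(b)$. In particular $u_n$ and $v_n$ are joined in $D_n$ by paths $\pi_n$ that shrink to $z$.

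Fix $z_0\in\Omega\setminus\{z\}$, a small $b$, and $a<b/2$. For large $n$ the Cauchy--Schwarz inequality gives
\[
\int_a^bL(\partial B(z,r))\,\frac{dr}r\le C\sum_{a/2\le|z_v-z|\le2b}\frac{d_v\rho_v}{|z_v-z|}\le C\sqrt{\log(b/a)} .
\]
So some circle $\partial B(z,r)$ with $a\le r\le b$ has $L\le C/\sqrt{\log(b/a)}$. Either this circle lies in the interior of $D_n$, or one of its arcs is a crosscut of $D_n$ that separates $\pi_n$ from $z_0$. Let $\tau$ be the circle or the crosscut, and let $X$ be the part of $D_n$ on the side of $\pi_n$. Then $\diam X\le2b+\varepsilon(b)$, so $X$ contains at most one marked vertex.

Apply Lemma~\ref{lem:max} to the set $S$ of vertices in $X$ that are not in $N(\tau)$. The neighbors of $S$ in $D_n-S$ belong to $N(\tau)$. If $m_i\in S$, then the bodies of $N(\tau)$ meet both $s_{i-1}$ and $s_i$, so the corner $s_{i-1}\cap s_i$ is within $CL(\tau)$ of them. Hence $\diam(P_{u_n}\cup P_{v_n})\le CL(\tau)$. Letting $a\to0$ proves the claim.

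\medskip
The claim also holds along subsequences. By the Arzel\`a--Ascoli argument a subsequence of the packings converges to a continuous map $f$ on $\overline\Omega$. We may assume that the frames converge to a possibly degenerate polygon $\Delta$, and that the measures $\sum|P_v|\delta_{z_v}$ converge to a measure $\mu$. Let $X\subset\Omega$ be compact. The tiles that belong to vertices near $X$ are disjoint and lie near $f(X)$. Therefore
\begin{equation}\label{eq:mu}
\mu(X)\le|f(X)|,\qquad\limsup_n\sum_{z_v\in X}d_v\rho_v\le C\sqrt{\mu(X)\,|X|}.
\end{equation}

\begin{claim}
The map $f$ is in $W^{1,2}(\Omega)$ and is differentiable almost everywhere. Moreover $\|Df\|^2\le C\det Df$ almost everywhere.
\end{claim}

For a segment in $\Omega$ we have $|f(x+h)-f(x)|\le\liminf L([x,x+h])$. The points $x$ for which $[x,x+h]$ meets $B_v$ form a set of area $2\rho_v|h|+\pi\rho_v^2$. Let $U$ be open with compact closure in $\Omega$, and let $U_h$ be its closed $2|h|$-neighborhood. Fatou's lemma and \eqref{eq:mu} give
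\[
\int_U|f(x+h)-f(x)|\,dx\le C|h|\sqrt{\mu(U_h)\,|U_h|}.
\]
So the distributional derivative of $f$ is a measure, and its variation on a compact set $X$ is at most $C\sqrt{\mu(X)|X|}$. Hence it is absolutely continuous, and $\|Df\|^2\le C\,d\mu/dx$ almost everywhere. In particular $Df\in L^2$.

Next apply Lemma~\ref{lem:max} to the vertices enclosed by a circle $\partial B(z,r)$ and not in $N(\partial B(z,r))$. Average over $r\in[s,2s]$ and use \eqref{eq:mu}. This gives $\diam f(B(z,s))\le C\sqrt{\mu(B(z,3s))}$, which is $O(s)$ for almost every $z$. By Stepanov's theorem $f$ is differentiable almost everywhere. Now \eqref{eq:mu} yields $d\mu/dx\le|\det Df|$ almost everywhere.

Finally, suppose that $\det Df(z)<0$. Let $\cF$ be the set of faces meeting a small disc around $z$. For large $n$ the curve $\gamma_\cF$ has winding number $-1$ about all points near $f(z)$, and the bodies of $\partial\cF$ avoid these points. This contradicts Lemma~\ref{lem:wind}, and the claim follows.

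\medskip
The map $f$ sends $\overline\Omega$ into $\Delta$, the marked points to the corners, and the arcs between them into the sides. Since the side lengths add up to $1$, it is not constant. So it is open, and it maps $\Omega$ into the interior of $\Delta$. The curve $f|_{\partial\Omega}$ winds once about each interior point of $\Delta$. As all local degrees are positive, each such point has exactly one preimage. Thus $f$ is quasiconformal. It is then a homeomorphism of the closures, so no side of $\Delta$ is degenerate.
\end{proof}

\begin{lemma}\label{lem:glue}
The limit $f$ satisfies $Df\in\Gamma$ almost everywhere.
\end{lemma}

\begin{proof}
Let $f$ be differentiable at $z$ with $A=Df(z)$ and $\det A>0$. By Lemma~\ref{lem:mono} it suffices to show $W(A)\le\det A$. We turn the packing near $z$ into an admissible family at little cost.

Put $\alpha(x)=f(z)+A(x-z)$ and fix a small $\eta>0$. Choose a square $Q\subset\Omega$ centered at $z$, of side length $s$, on which $|f-\alpha|\le\eta s$. Let $Q_j$ be the concentric square of side length $(1-j\eta)s$. Choose $\chi:\R^2\to[0,1]$ with $\chi=0$ on $Q_2$, with $\chi=1$ outside $Q_1$, and with Lipschitz constant $2/(\eta s)$. Write $P_v=p_v+r_vK_v$ and $c=2\kappa+\|A\|+4$. For $z_v\in Q_3$ let $P'_v=P_v$. For the other $v\in V(Q)$ let
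\[
P'_v=p'_v+c\,(r_v+\rho_v)K_v,\qquad p'_v=p_v+\chi(z_v)\bigl(\alpha(z_v)-p_v\bigr).
\]

Let $n$ be large. If all vertices of an edge or face are in $V(Q_2)$, their bodies have only grown. So they still intersect, and the hole has not grown. Any other edge or face in $V(Q)$ has no vertex in $V(Q_3)$. Let $u$ be its vertex with the smallest $r_u$, and let $v$ be another of its vertices. We have $|p_u-p_v|\le2\kappa r_v$, $|z_u-z_v|\le\rho_v$ and $|\alpha(z_u)-p_u|\le2\eta s$. Therefore
\begin{align*}
|p'_u-p'_v|&\le|p_u-p_v|+|A(z_u-z_v)|+|\chi(z_u)-\chi(z_v)|\,|\alpha(z_u)-p_u|\\
&\le2\kappa r_v+(\|A\|+4)\rho_v .
\end{align*}
So $p'_u\in P'_v$, and the bodies of this edge or face have a common point. A fringe vertex has $p'_v=\alpha(z_v)$, and its body contains $B(\alpha(z_v),\|A\|\rho_v)$. Hence a translate of the family $(P'_v)$ is $A$-admissible on $Q$.

By (P2), the unchanged bodies and the remaining holes have total area at most $|f(Q)|+o(1)\le(\det A+C\eta)s^2+o(1)$. The changed bodies have total area at most
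\[
C\sum_{z_v\in Q\setminus Q_3}(r_v^2+\rho_v^2)\le C\,|f(\overline{Q\setminus Q_3})|+C\,|Q\setminus Q_3|+o(1)\le C\eta s^2+o(1).
\]
The constants here do not depend on $\eta$. Letting $n\to\infty$ gives $W(A)\le\det A+C\eta$.
\end{proof}

\begin{lemma}\label{lem:unique}
There is at most one quasiconformal homeomorphism $f$ of $\Omega$ onto a frame that maps the marked points to the respective corners and has $Df\in\Gamma$ almost everywhere.
\end{lemma}

\begin{proof}
Let $f$ and $\tilde f$ be two such maps, onto frames $\Delta$ and $\tilde\Delta$. The map $h=\tilde f\circ f^{-1}$ is quasiconformal and sends each side of $\Delta$ to the corresponding side of $\tilde\Delta$. By \eqref{eq:mono} we have $\tr Dh\le2\sqrt{\det Dh}$ almost everywhere. By the divergence theorem, $\frac12\int_\Delta\tr Dh$ is half the sum of the side lengths of $\Delta$ multiplied by the support numbers of $\tilde\Delta$. This is the mixed area $V(\Delta,\tilde\Delta)$. Hence
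\[
V(\Delta,\tilde\Delta)\le\int_\Delta\sqrt{\det Dh}\le\sqrt{|\Delta|\,|\tilde\Delta|}.
\]
Minkowski's inequality states the reverse, with equality only for homothetic polygons. So $\Delta=\tilde\Delta$ by the normalization, and equality holds throughout. It follows that $\det Dh=1$ and $\tr Dh=2$ almost everywhere. Being quasiconformal with Jacobian $1$, the map $h$ is Lipschitz.

The vector field $u=h-\mathrm{id}$ satisfies $\operatorname{div}u=0$ and $\det Du=0$, and it is tangent to $\partial\Delta$. Thus $u=(-\psi_y,\psi_x)$ for a function $\psi\in C^{1,1}$ that vanishes on $\partial\Delta$ and has $\det D^2\psi=0$ almost everywhere. By the area formula, $\nabla\psi(\Delta)$ is a null set. If $\psi$ did not vanish identically, then $\psi-\ip\xi\cdot$ would have an interior extremum for all small $\xi$, and $\nabla\psi(\Delta)$ would contain a disc. So $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
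By Lemmas~\ref{lem:compact} and~\ref{lem:glue}, every subsequence of the packings has a further subsequence that converges to a map with the stated properties. By Lemma~\ref{lem:unique} this map is always the same.
\end{proof}

\section{Conformal Limits}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:conformal}]
Let $R$ be a rotation. If $R\cT$ denotes the moved triangulation, then $\nu_{AR}(\cT,U)=\nu_A(R\cT,RU)$. So a symmetry of the first kind gives $W(AR)=W(A)$ and $\Gamma R=\Gamma$. Rotating all bodies shows in the same way that a symmetry of the second kind gives $R\Gamma=\Gamma$.

Suppose that all rotations are symmetries of the first kind. Fix $A\in\Gamma$ with $\det A>0$. Let $A'\in\Gamma$ have positive determinant, and let $\lambda_1,\lambda_2$ be the singular values of $M=A^{-1}A'$. Inequality \eqref{eq:mono} for $AR$ and $A'$ says that $\tr(R^{-1}M)\le2\sqrt{\lambda_1\lambda_2}$. The maximum of the left side over $R$ is $\lambda_1+\lambda_2$. Hence $\lambda_1=\lambda_2$, and $M$ is a multiple of a rotation. Thus $A^{-1}\circ f$ is a weak solution of the Cauchy--Riemann equations, and so it is conformal.

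If in addition $R_0$ is a symmetry of the second kind, then $A^{-1}R_0A$ is a rotation. So $R_0$ preserves the ellipse $A(B(0,1))$. If the angle of $R_0$ is not in $\pi\mathbb Z$, this ellipse is a disc. Then $A$ and $f$ are conformal.

When the two kinds are interchanged, the same argument applies to $M=A'A^{-1}$ and $AR_0A^{-1}$.
\end{proof}

\subsection{Random triangulations}

Our last example below is taken from~\cite{GMS2}. Let $\gamma\in(0,\sqrt2]$. Take a $0$-quantum cone in $\gamma$-Liouville quantum gravity, an independent whole-plane space-filling $\mathrm{SLE}_{16/\gamma^2}$ curve $\eta$ parametrized by quantum area, and $\theta$ uniform in $[0,1]$. The cells $\eta([x-1,x])$, $x\in\theta+\mathbb Z$, are Jordan domains that tile the plane, with three cells at each corner. We call the dual triangulation the \emph{infinite mated-CRT map}. Its law is rotation invariant up to dilation. It is proved in~\cite{GMS2} that the tiling satisfies (H1) and (H2), and that the cell $C_0$ containing the origin satisfies
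\begin{equation}\label{eq:crt}
\E\bigl[\deg(C_0)\diam(C_0)^2/|C_0|\bigr]<\infty .
\end{equation}

\begin{corollary}
Let $K$ be a convex body with a rotational symmetry of order at least three, for example a regular polygon or a disc. In each of the following cases the packings almost surely converge to the conformal map of $\Omega$ onto a frame that sends the marked points to the corners.
\begin{enumerate}[(i)]
\item $\cT$ is the Poisson--Delaunay triangulation and all prototypes equal $K$.
\item $\cT$ is the triangular lattice and the prototypes are independent, uniformly rotated copies of an arbitrary convex body.
\item $\cT$ is the infinite mated-CRT map with $\gamma\le\sqrt2$ and all prototypes equal $K$.
\end{enumerate}
\end{corollary}

\begin{proof}
The Poisson--Delaunay triangulation is stationary, ergodic and isotropic, and the length of the longest edge at a typical vertex has all moments. In (ii) we shift the lattice uniformly at random. This is harmless, because the conclusion of Theorem~\ref{thm:main} is not affected by translating $\cT$. The rotation by $\pi/3$ is then a symmetry of the first kind, and all rotations are symmetries of the second kind.

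In (iii), each face can be drawn within its three cells. Let $z_v$ be the centroid of the cell $C_v$, and let $\rho_v$ be the diameter of the union of $C_v$ and its neighbors. Then $\rho_v^2\le9\sum_u\diam(C_u)^2$, where $u$ runs through $v$ and its neighbors. By (H1), the expectation in (H3) equals $\pi\E[\rho_0^2/|C_0|]$, where $\rho_0$ belongs to $C_0$. A second application of (H1) exchanges the roles of $u$ and $v$ and bounds this by $9\pi\E[(\deg(C_0)+1)\diam(C_0)^2/|C_0|]$. This is finite by \eqref{eq:crt}.

In all three cases Theorem~\ref{thm:conformal} applies.
\end{proof}

For squares in a rectangle, the aspect ratio of the frame is the vertex extremal length of $D_n$ between two opposite boundary paths~\cite{SchSq}. So in cases (i) and (iii) the vertex extremal length of a quadrilateral converges to its classical extremal length, with no correction factor.

\subsection{The triangular lattice}

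Let $\cT$ be the triangular lattice $\Lambda$, with edge vectors $e_1$, $e_2$ and $e_3=e_2-e_1$ at angles $0$, $\pi/3$ and $2\pi/3$. Let all prototypes equal $K$, and let $\|\cdot\|_K$ be the norm with unit ball $K-K$.

\begin{theorem}
The limit $f$ satisfies
\begin{equation}\label{eq:CR}
\|\partial_{e_1}f\|_K=\|\partial_{e_2}f\|_K=\|\partial_{e_3}f\|_K\quad\text{almost everywhere.}
\end{equation}
Let $K$ be a regular $m$-gon. If $3$ divides $m$, then $f$ is conformal. Otherwise $f$ is conformal only when it is a similarity.
\end{theorem}

\begin{proof}
Let $\det A>0$ and suppose that the numbers $\|Ae_j\|_K$ are not all equal. We show that $A\notin\Gamma$. Take an $A$-admissible family on a half-open fundamental parallelogram of $N\Lambda$, and extend it by $P_{v+\lambda}=P_v+A\lambda$ for $\lambda\in N\Lambda$. As in the proof of subadditivity, (P1) holds and no new holes appear. Form the Minkowski average of the $N^2$ families $(P_{v+\lambda}-A\lambda)_v$ with $\lambda\in\Lambda/N\Lambda$. It has the form $Av+p+rK$, and by convexity its cost per vertex is no larger.

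By (P1) we have $r\ge\max_j\|Ae_j\|_K$. So in one of the three directions neighboring bodies overlap, and their intersection contains a disc whose radius depends only on $A$ and $K$. By Lemma~\ref{lem:wind}(i) the tiles cover the plane. Hence the cost per vertex exceeds the area of $\R^2/A\Lambda$ by a positive amount that does not depend on $N$. This gives $W(A)>\det A$ and proves \eqref{eq:CR}.

Now let $K$ be a regular $m$-gon. Then $K-K$ is a regular polygon, and it is invariant under the rotation $R$ by $\pi/3$ exactly if $3$ divides $m$. Suppose it is. Let $\det A>0$ and $\|Ae_j\|_K=1$ for all $j$, and put $x=Ae_1$. The points $Ae_3$ and $Ae_2$ lie on the boundary of $K-K$, to the left of $x$, and their difference is $x$. The length of the chords parallel to $x$ is a concave function of their distance from the origin, with maximum $2|x|$ at distance $0$. No side parallel to $x$ is longer than $|x|$. So there is only one such pair of points, namely $R^2x$ and $Rx$. Hence $A$ is conformal, and so is $f$.

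If $3$ does not divide $m$, no two side normals of $K-K$ differ by $\pi/3$. Then $\|x\|_K=\|Rx\|_K$ holds for only finitely many directions $x$. For a conformal $f$, equation \eqref{eq:CR} forces the argument of $f'$ to be constant. So $f'$ is constant.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} gives no rate of convergence. For a prototype without symmetry we also do not know how the linear map $A$ in Theorem~\ref{thm:conformal} depends on the shape. We have not touched the conjecture of~\cite{FSS} that the iteration over five color forests terminates. Our results describe the representation that this algorithm is meant to compute.

We treated mated-CRT maps only in infinite volume and only for $\gamma\le\sqrt2$, where the cells give a plane drawing directly. The finite maps and the range $\gamma>\sqrt2$ need additional arguments. Uniform random triangulations come with no drawing at all. Since the limit in Theorem~\ref{thm:conformal} does not depend on the shape, we expect the following.

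\begin{conjecture}
Take a uniform random simple triangulation of a disc with $n$ vertices, a boundary of length about $\sqrt n$, and three uniformly chosen marked boundary vertices. Pack it into a triangular frame, once with circles and once with regular $m$-gons. Then the maximal distance between the two bodies of a vertex tends to $0$ in probability.
\end{conjecture}

\end{document}
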